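\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sop}{S^{\mathrm{op}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{KPZ fluctuations of entanglement in random CNOT circuits\\ from double cosets of parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
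We prove the KPZ fluctuations of entanglement predicted by Nahum, Ruhman, Vijay and Haah for a family of random quantum circuits with finite local dimension. The local dimension is any prime power $Q$, and the gates are uniform elements of $\GL_2(\F_Q)$. For qubits these are the gates generated by CNOTs. From a domain wall, the von Neumann entropy has GUE Tracy--Widom fluctuations of order $t^{1/3}$. From a flat product state, the limit is a sum of two independent GOE variables. The operator entanglement converges to a sum of two independent Airy sheets. For the brickwork circuit we find the exact line tension and the limiting law.

The entropy is a sum of two ranks, each of which labels a double coset of parabolic subgroups and evolves as an exclusion process. The two processes are driven by the same gates, and the black noise property of the directed landscape is used to separate them.
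\end{abstract}

\section{Introduction}

Nahum, Ruhman, Vijay and Haah \cite{NRVH} predicted that entanglement growth in a one-dimensional random quantum circuit lies in the KPZ (Kardar--Parisi--Zhang) universality class. According to this prediction, the entropy across a bond grows linearly in the time $t$, fluctuates on the scale $t^{1/3}$, and is correlated over distances of order $t^{2/3}$. The entropy should also be the cost of a minimal cut through the circuit, with a line tension depending on the direction of the cut \cite{JHN}. See \cite{FKNV} for a survey.

In \cite{NRVH} the prediction is derived for the Hartley entropy, and for the other entropies in the limit of infinite local dimension. In both cases the fluctuations come from the random positions of the gates. At finite local dimension, the evidence for the von Neumann and R\'enyi entropies consists of simulations, a heuristic description of the endpoints of stabilizers as a driven lattice gas \cite{NRVH}, and a replica expansion for large dimension \cite{ZN}. The entropy can be computed exactly in certain dual-unitary circuits \cite{BKP}, but there it is deterministic. We know of no circuit with finite local dimension for which KPZ fluctuations of the von Neumann entropy have been proved.

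Here we prove them for circuits whose gates are uniformly random invertible linear maps of two neighboring qudits. The local dimension is any prime power, so qubits are included. The exponents are the predicted ones, and we identify the limits (Theorems \ref{Main} and \ref{Brick}). In general the limit is a sum of two independent KPZ fields, and for a domain wall only one of them contributes. The minimal cut formula holds with a logarithmic error, again with two cuts (Theorem \ref{Cut}). Our results concern the operator entanglement and initial states of CSS type. The prediction remains open for Haar gates and for uniformly random Clifford gates.

The starting point is an idea of Kuan \cite{K}. He identifies multi-species particle configurations with double cosets of parabolic subgroups of the symmetric group, and shows that the dynamics preserves an explicit $q$-exchangeable law on the fibers over a coarser process. We use the same structure in $\GL_N(\F_Q)$, with $q=1/Q$. The double cosets are now labeled by ranks of corners of a matrix, and these ranks compute the entanglement. The law on the fibers is uniform, and this gives the minimal cut formula. The link between flags over finite fields and Hecke algebras goes back to Iwahori \cite{I}, and random walks on Hecke algebras were identified with exclusion processes in \cite{DR,Bu}. The Bruhat decomposition has also been used to sample Clifford operators \cite{BM}.

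This produces two multi-species exclusion processes, and the limit of each one is known from the work of Aggarwal, Corwin and Hegde \cite{ACH,ACH2}. However, the two are driven by the same gates, and the entropy depends on their joint law. We show that on every time interval their maximal correlation is at most a constant $\theta<1$. Such a bound tensorizes over time intervals \cite{W}. Since the directed landscape is a black noise \cite{HP}, it forces the two limits to be independent.

Section \ref{sec:back} contains lemmas on flags, entanglement and the directed landscape. Section \ref{sec:cont} treats circuits in continuous time, and section \ref{sec:brick} treats the brickwork circuit.

\section{Background and preliminary lemmas}\label{sec:back}

\subsection{Flags and double cosets}

Let $\F$ be the field with $Q$ elements, let $q=1/Q$, and let $e_1,\ldots,e_N$ be the standard basis of $\F^N$. For $0\le x\le N$ put
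$$
E_x^+=\mathrm{span}(e_i: i\le x),\qquad E_x^-=\mathrm{span}(e_i:i>x).
$$
The stabilizer of all the $E_x^+$ is the group $B$ of invertible upper triangular matrices.

A \emph{flag} is a chain of subspaces $\cF_0\subset\cdots\subset\cF_N$ with $\dim\cF_x=x$. Fix another chain $0=V_0\subseteq V_1\subseteq\cdots\subseteq V_n=\F^N$, and give the site $i$ the \emph{species}
$$
\kappa(i)=\min\{k: V_k\cap\cF_i\not\subseteq\cF_{i-1}\}.
$$
Then
\begin{equation}\label{count}
\dim(V_k\cap\cF_x)=\#\{i\le x:\kappa(i)\le k\}.
\end{equation}
If $\cF=gE^+$ and $P$ is the parabolic subgroup fixing the $V_k$, then by the Bruhat decomposition $\kappa$ labels the double coset $PgB$. The words $\kappa$ correspond to the cosets of a Young subgroup, which is how configurations are encoded in \cite{K}. A single number in \eqref{count} labels a double coset of two maximal parabolic subgroups.

\begin{lemma}\label{Step}
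Let $a\le b$ be the species at the sites $i$ and $i+1$, listed in increasing order. Replace $\cF_i$ by any of the $Q+1$ subspaces strictly between $\cF_{i-1}$ and $\cF_{i+1}$. The species at the other sites do not change, and the species at $i,i+1$ are still $a,b$ in some order. If $a<b$, then one choice gives $(\kappa(i),\kappa(i+1))=(a,b)$ and the other $Q$ choices give $(b,a)$.
\end{lemma}
\begin{proof}
The species at the other sites are defined without using $\cF_i$. Let $P_k$ be the image of $V_k\cap\cF_{i+1}$ in the plane $\cF_{i+1}/\cF_{i-1}$. It does not depend on $\cF_i$, and by \eqref{count} its dimension is $1_{\{k\ge a\}}+1_{\{k\ge b\}}$. So $a$ and $b$ do not change. Finally, $\kappa(i)$ is the least $k$ for which $P_k$ contains the line $\cF_i/\cF_{i-1}$. When $a<b$, this is $a$ if that line equals $P_a$, and $b$ otherwise.
\end{proof}

In particular, the uniform measure on flags projects to a measure in which exchanging two neighboring species changes the probability by a factor $q$. This is the $q$-exchangeability of \cite{GO,K}. The next lemma is the consequence of uniformity inside a double coset that we will need.

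\begin{lemma}\label{Generic}
Let $V\subseteq\F^N$ be a fixed subspace, and let $W$ be a random subspace whose law is invariant under $B$. Put
$$
\Delta=\dim(V\cap W)-\max_{0\le y\le N}\left\{\dim(V\cap E_y^+)+\dim(W\cap E_y^+)-y\right\}.
$$
Then $\Delta\ge0$ and $\E\, Q^{\Delta}\le N+1$.
\end{lemma}
\begin{proof}
Write $g(y)=\dim(V\cap E_y^+)$ and $f(y)=\dim(W\cap E_y^+)$. Two subspaces of $E_y^+$ with these dimensions meet in dimension at least $g(y)+f(y)-y$, so $\Delta\ge0$.

The function $f$ is unchanged by the action of $B$, so the conditional law of $W$ given $f$ is still $B$-invariant. The group $B$ acts transitively on $E_y^+\setminus E_{y-1}^+$. For $v$ in this set it follows that
$$
\mathbb{P}(v\in W\mid f)=\frac{Q^{f(y)}-Q^{f(y-1)}}{Q^y-Q^{y-1}}\le Q^{f(y)-y},
$$
because $f(y)-f(y-1)\in\{0,1\}$. Summing over $v\in V$, and counting $v=0$ as the term $y=0$, gives
$$
\E\left[Q^{\dim(V\cap W)}\mid f\right]\le\sum_{y=0}^NQ^{g(y)+f(y)-y}.
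$$
Now divide by the largest term.
\end{proof}

\subsection{Interpretation as entanglement}

A \emph{qudit} is a Hilbert space with orthonormal basis $|a\rangle$, $a\in\F$. A chain of $N$ qudits has the basis $|a\rangle$, $a\in\F^N$. A matrix $M\in\GL_N(\F)$ defines the unitary $U_M|a\rangle=|Ma\rangle$, and a subspace $V\subseteq\F^N$ defines the \emph{CSS state}
$$
|V\rangle=|V|^{-1/2}\sum_{a\in V}|a\rangle.
$$
Clearly $U_M|V\rangle=|MV\rangle$. All entropies use logarithms to the base $Q$. The following is a standard fact about stabilizer states \cite{Fat}.

\begin{lemma}\label{Ent}
Split the sites into two sets $L$ and $R$, and let $V_L,V_R$ be the subspaces of $V$ supported on them. The von Neumann entropy and all R\'enyi entropies of the restriction of $|V\rangle$ to $L$ equal $\dim V-\dim V_L-\dim V_R$.
\end{lemma}
\begin{proof}
Each coset of $V_L\oplus V_R$ in $V$ is the product of a coset of $V_L$ and a coset of $V_R$. If the $L$-part of $a\in V$ lies in $V_L$, then its $R$-part lies in $V_R$, and conversely. So distinct cosets have disjoint projections to $\F^L$ and to $\F^R$. Grouping the sum by cosets gives a Schmidt decomposition with equal coefficients.
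\end{proof}

The \emph{bond} $x$ lies between the sites $x$ and $x+1$. Given $M$, let $\cF_x^\pm=M^{-1}E_x^\pm$, and define
\begin{equation}\label{ranks}
\begin{aligned}
r^+(y,x)&=\rank(M_{ij})_{i>x,\,j\le y}=y-\dim(E_y^+\cap\cF_x^+),\\
r^-(y,x)&=\rank(M_{ij})_{i\le x,\,j>y}=N-y-\dim(E_y^-\cap\cF_x^-),\\
h^\pm(x)&=\dim V-\dim(V\cap\cF_x^\pm).
\end{aligned}
\end{equation}
Let $S(x)$ be the entanglement entropy of $U_M|V\rangle$ across the bond $x$. The \emph{operator entanglement} $\Sop(y,x)$ is the entropy of $U_M$, regarded as a state of its $2N$ inputs and outputs, when $L$ consists of the inputs $j\le y$ and the outputs $i\le x$. This state is the CSS state of the graph of $M$. Lemma \ref{Ent} therefore gives
\begin{equation}\label{split}
S(x)=h^+(x)+h^-(x)-\dim V,\qquad \Sop(y,x)=r^+(y,x)+r^-(y,x).
\end{equation}
Splitting the sum in a matrix product at the index $z$ shows that
\begin{equation}\label{sub}
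r^\pm_{M_2M_1}(y,x)\le r^\pm_{M_1}(y,z)+r^\pm_{M_2}(z,x).
\end{equation}
The functions in \eqref{ranks} change by at most $1$ when an argument changes by $1$. We extend them, and the entropies, to real arguments by linear interpolation in each variable.

\medskip
\textbf{Example.} Let $Q=N=2$ and $V=\langle e_1\rangle$, so that $|V\rangle=|{+}\,0\rangle$. The six elements of $\GL_2(\F_2)$ are generated by the two CNOT gates. They send $V$ to $\langle e_1\rangle$, $\langle e_2\rangle$ and $\langle e_1+e_2\rangle$ equally often. At the bond $1$, the pair $(h^+,h^-)$ is then $(0,1)$, $(1,0)$ or $(1,1)$. The last case is a Bell state, with $S=1$. Each of $h^+$ and $h^-$ equals $1$ with probability $2/3$, but they are not independent.

\subsection{The directed landscape}

The directed landscape $\cL(y,s;x,s')$, defined for $s<s'$, is the random continuous function constructed in \cite{DOV}. Its restrictions to disjoint time intervals are independent, and
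\begin{equation}\label{comp}
\cL(y,s;x,s'')=\max_z\left\{\cL(y,s;z,s')+\cL(z,s';x,s'')\right\},\qquad s<s'<s''.
\end{equation}
The function $\cS(y,x)=\cL(y,0;x,1)$ is the Airy sheet, and $\cL(y,s;x,s+\delta)$ has the law of $\delta^{1/3}\cS(\delta^{-2/3}y,\delta^{-2/3}x)$. The variable $\cS(0,0)$ has the Tracy--Widom law $F_{\mathrm{GUE}}$. For every $x$, the variable $\sup_y\cS(y,x)$ has distribution function $F_{\mathrm{GOE}}(2^{2/3}\,\cdot\,)$ \cite{J,CQR}.

A square-integrable function $f$ of $K$ independent random elements has the orthogonal Efron--Stein decomposition $f=\sum_{I\subseteq\{1,\ldots,K\}}f_I$. Here $f_I$ depends only on the elements indexed by $I$, and has mean zero in each of them.

\begin{proposition}[\cite{HP,Ts}]\label{Black}
Let $f$ be a square-integrable function of the directed landscape on the time interval $[0,1]$, with $\E f=0$. Decompose it with respect to the $K=2^k$ dyadic time intervals of length $1/K$. For every $0\le\theta<1$,
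$$
\lim_{k\to\infty}\sum_I\theta^{2|I|}\|f_I\|^2=0.
$$
\end{proposition}
\begin{proof}
Himwich and Parekh \cite{HP} prove that the directed landscape is a black noise in the time direction. For a black noise, the spectral measure $\mu_f$ is a finite measure carried by infinite compact sets, and almost all of these avoid the dyadic points \cite{Ts}. The number $\|f_I\|^2$ is the $\mu_f$-measure of the sets that meet exactly the intervals in $I$. An infinite set meets a number of intervals that tends to infinity with $k$, so dominated convergence applies.
\end{proof}

\begin{definition}
Two random elements $X,Y$ have \emph{maximal correlation at most $\theta$} if
$$
|\Cov(\varphi(X),\psi(Y))|\le\theta\sqrt{\Var\varphi(X)\,\Var\psi(Y)}
$$
for all square-integrable $\varphi(X)$ and $\psi(Y)$.
\end{definition}

It is enough to check this on dense sets of functions. The next proposition makes no reference to circuits. Random continuous functions are always given the topology of uniform convergence on compact sets.

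\begin{proposition}\label{Indep}
For each $t$ and all dyadic $0\le s<s'\le1$, let $\cL_t^+(\cdot,s;\cdot,s')$ and $\cL_t^-(\cdot,s;\cdot,s')$ be random continuous functions on $\mathbb{R}^2$. Assume the following as $t\to\infty$.

(i) Each of them converges in law to $\cL(\cdot,s;\cdot,s')$.

(ii) For fixed $x,y,z$ and $s<s'<s''$, with a deterministic error,
$$
\cL_t^\pm(y,s;x,s'')\ge\cL_t^\pm(y,s;z,s')+\cL_t^\pm(z,s';x,s'')-o(1).
$$

(iii) The pairs $(\cL_t^+,\cL_t^-)(\cdot,s;\cdot,s')$ belonging to disjoint intervals $(s,s']$ are independent.

(iv) There is a constant $\theta<1$ such that every such pair has maximal correlation at most $\theta$.

\noindent Then $(\cL_t^+,\cL_t^-)(\cdot,0;\cdot,1)$ converges in law to a pair of independent Airy sheets.
\end{proposition}
\begin{proof}
By (i), every sequence of times has a subsequence along which all of these countably many functions converge jointly. Conditions (ii) and (iii) pass to the limit. So does (iv), by testing with bounded continuous functions. Let $(X,Y)$ be the limit on the interval $(0,1]$. Fix $K=2^k$, and let $(X_i,Y_i)$ be the limit on the $i$th interval of length $1/K$.

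By (i) and (iii), $(X_1,\ldots,X_K)$ has the law of the corresponding sheets of a directed landscape. By (ii), $X$ is at least the composition of $X_1,\ldots,X_K$ as in \eqref{comp}. At each point these two functions have the same law, so they agree almost surely. By continuity they agree everywhere. Likewise $Y$ is the composition of $Y_1,\ldots,Y_K$.

Let $T_i$ be conditional expectation given $Y_i$, acting on functions of $X_i$. It preserves constants and means, and by (iv) it has norm at most $\theta$ on functions with mean zero. By (iii), conditional expectation given $(Y_1,\ldots,Y_K)$ acts on functions of $(X_1,\ldots,X_K)$ as $T_1\otimes\cdots\otimes T_K$. It therefore maps the component indexed by $I$ into the component indexed by $I$, with norm at most $\theta^{|I|}$. For bounded $\varphi$ and $f=\varphi(X)-\E\varphi(X)$ we obtain
$$
\left\|\E[f\mid Y]\right\|^2\le\left\|\E[f\mid Y_1,\ldots,Y_K]\right\|^2\le\sum_I\theta^{2|I|}\|f_I\|^2.
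$$
The norms $\|f_I\|$ are the same as for the function $\varphi(\cS)-\E\varphi(\cS)$ of a directed landscape. Indeed, that function depends on each time interval only through its sheet. Letting $k\to\infty$ in Proposition \ref{Black} gives $\E[f\mid Y]=0$. Thus $X$ and $Y$ are independent.
\end{proof}

\section{Circuits in continuous time}\label{sec:cont}

\subsection{Dynamics}\label{sec:dyn}

Every bond carries an independent Poisson clock of rate $1$. When the clock at the bond $i$ rings, the gate $U_g$ is applied to the qudits $i$ and $i+1$, where $g$ is an independent uniform element of $\GL_2(\F)$. On a finite chain, let $M(t)$ be the product of the gates up to time $t$, with later gates on the left. We write $\cF^\pm(t)$, $r^\pm(y,x;t)$, $h^\pm(x,t)$, $S(x,t)$ and $\Sop(y,x;t)$ for the quantities attached to $M(t)$.

A gate is in the \emph{past} of $(x,t)$ if it begins a time-ordered sequence of gates that ends on the bond $x$ by time $t$, in which consecutive gates share a site. All other gates can be commuted to the end of the circuit, where they preserve $E_x^\pm$. So they do not affect $\cF_x^\pm(t)$. The expected number of such sequences of length $k$ is at most $(3t)^k/k!$. Hence on $\Z$ the past is almost surely finite, and with probability tending to $1$ as $t\to\infty$ it lies within distance $t^2$ of $x$. We define $r^\pm$ and $\Sop$ on $\Z$ as their common values on all sufficiently long intervals.

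\subsection{Initial conditions}

For $A\subseteq\Z$, consider the product state with $|+\rangle=Q^{-1/2}\sum_a|a\rangle$ at the sites of $A$ and $|0\rangle$ at the other sites. On a finite chain this is $|V\rangle$ for $V=\mathrm{span}(e_i:i\in A)$. Put
$$
J^\pm(x,t)=h^\pm(x,t)-h^\pm(x,0).
$$
These are again independent of the interval once it is long enough. Since $S(x,0)=0$, equation \eqref{split} becomes
\begin{equation}\label{SJ}
S(x,t)=J^+(x,t)+J^-(x,t).
\end{equation}

\begin{definition}
The \emph{domain wall} is the state with $A=\Z\cap(-\infty,0]$. A state is \emph{flat with density} $\rho\in(0,1)$ if $|\#(A\cap(a,b])-\rho(b-a)|$ is bounded over all integers $a<b$.
\end{definition}

Every periodic $A$ other than $\emptyset$ and $\Z$ is flat. An example is $|\cdots{+}\,0\,{+}\,0\cdots\rangle$.

\subsection{Markov projections}

In this paper, multi-species ASEP is the process in which neighboring species $a<b$ change from $(a,b)$ to $(b,a)$ at rate $Q/(Q+1)$, and back at rate $1/(Q+1)$. Single-species ASEP is the case of two species, where the smaller one is called a particle. Let $\kappa_t$ be the process started from $\kappa_0(i)=i$, and let
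$$
H_t(y,x)=\#\{i>x:\kappa_t(i)\le y\}.
$$
It is convenient to put
$$
R^+(y,x;t)=r^+(y,x;t),\qquad R^-(y,x;t)=r^-(y,x;t)-(x-y).
$$
Both satisfy \eqref{sub}.

\begin{proposition}\label{Markov}
(a) On a finite chain, each of $\cF^+(t)$ and $\cF^-(t)$ is a Markov process with respect to the filtration of the whole circuit. When the clock at the bond $i$ rings, $\cF_i^\pm$ is replaced by a uniform subspace strictly between $\cF_{i-1}^\pm$ and $\cF_{i+1}^\pm$.

(b) On a finite chain, the law of $\cF^\pm(t)$ is invariant under the stabilizer of $E^\pm$.

(c) Each of the arrays $R^+(\cdot,\cdot;t)$ and $R^-(\cdot,\cdot;t)$ has the law of $H_t$.

(d) $J^+(x,t)$ has the law of the net current through the bond $x$ for ASEP with initial particles at $A$. The same holds for $J^-(x,t)$, with the complement of $A$ in place of $A$.
\end{proposition}
\begin{proof}
(a) A gate $g$ on the bond $i$ replaces $M$ by $gM$, and it preserves $E_j^\pm$ for $j\ne i$. The two remaining subspaces become
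\begin{equation}\label{lines}
\cF_i^+=M^{-1}(E_{i-1}^++\ell),\qquad\cF_i^-=M^{-1}(E_{i+1}^-+\ell'),
\end{equation}
where $\ell=g^{-1}\langle e_i\rangle$ and $\ell'=g^{-1}\langle e_{i+1}\rangle$. The pair $(\ell,\ell')$ is uniform among the $Q(Q+1)$ ordered pairs of distinct lines in $\mathrm{span}(e_i,e_{i+1})$. In particular, each line is uniform.

(b) The transition rule in (a) commutes with the action of $\GL_N(\F)$, and $\cF^\pm(0)=E^\pm$.

(c), (d) By (a) and Lemma \ref{Step}, the species of $\cF^+(t)$ with respect to any fixed chain evolve as multi-species ASEP. Take the chains $(E_y^+)_y$ and $0\subseteq V\subseteq\F^N$, and use \eqref{count}. This proves the claims for the sign $+$.

Reversing the order of the sites preserves the law of the circuit and exchanges the two signs. The law of $\kappa_t$ is invariant under reversing both the sites and the species. So $r^-$ has the law of
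$$
\#\{i\le x:\kappa_t(i)>y\}=H_t(y,x)+x-y.
$$
Similarly, $J^-$ is the current to the left in an ASEP that drifts to the left. This is the current to the right of its holes, which drift to the right. The statements on $\Z$ follow by letting the interval grow.
\end{proof}

\subsection{Previous results from ASEP}

Let
$$
\gamma=\frac{Q-1}{Q+1},\qquad\tau=\gamma t,
$$
and for $\alpha\in(-1,1)$ let
\begin{equation}\label{scales}
\rho=\frac{1-\alpha}{2},\qquad\chi=\rho(1-\rho),\qquad\sigma=(\chi^2\tau)^{1/3},\qquad\beta=2(\chi\tau^2)^{1/3}.
\end{equation}
Thus $\sigma$ is of order $t^{1/3}$ and $\beta$ is of order $t^{2/3}$. Both are even in $\alpha$.

\begin{theorem}[Aggarwal--Corwin--Hegde]\label{Known}
Let $t\to\infty$.

(a) \cite{ACH} As a function of $(y,x)$,
$$
\frac{\rho^2\tau-\rho\beta(x-y)-H_t(\beta y-\alpha\tau,\beta x)}{\sigma}\ \Longrightarrow\ \cS(y,x).
$$

(b) \cite{ACH2} Start ASEP from sets $A_t$ that are flat with density $\rho$, with a bound independent of $t$. The net current $J$ through the bond $0$ up to time $t$ satisfies
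$$
\frac{\chi\tau-J}{\sigma}\ \Longrightarrow\ \sup_y\cS(y,0).
$$
\end{theorem}

The one-point case of (a) is due to Tracy and Widom \cite{TW}. Part (b) is the flat case of convergence to the KPZ fixed point; see also \cite{QS}.

\subsection{Statement of main theorems}

The first theorem is the minimal cut formula. It holds for all CSS states, including entangled ones.

\begin{theorem}\label{Cut}
Start a chain of $N$ qudits from any state $|V\rangle$. For all $x$ and $t$,
$$
h^\pm(x,t)=\min_{0\le y\le N}\left\{h^\pm(y,0)+r^\pm(y,x;t)\right\}-\Delta^\pm,
$$
where $\Delta^\pm\ge0$ and $\E\,Q^{\Delta^\pm}\le N+1$. In particular, $S(x,t)+\dim V$ is the sum of the two minima, up to an error that is $O(\log N)$ in probability, uniformly in $V$, $x$ and $t$.
\end{theorem}

\begin{theorem}\label{Main}
Let $Q$ be any prime power, fix $\alpha\in(-1,1)$, and use the notation \eqref{scales}. Let $\cS^+$ and $\cS^-$ be independent Airy sheets. The circuit on $\Z$ has the following limits as $t\to\infty$.

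(a) From the domain wall,
$$
\mathbb{P}\left(\frac{\tfrac14(1-|\alpha|)^2\tau-S(\lfloor\alpha\tau\rfloor,t)}{\sigma}\le s\right)\longrightarrow F_{\mathrm{GUE}}(s).
$$

(b) As a function of $(y,x)$,
$$
\frac{\tfrac12(1+\alpha^2)\tau+\alpha\beta(x-y)-\Sop(\beta y-\alpha\tau,\beta x;t)}{\sigma}\ \Longrightarrow\ \cS^+(y,x)+\cS^-(y,x).
$$

(c) From any flat state with density $\rho$, in the sense of finite-dimensional distributions in $x$,
$$
\frac{2\chi\tau-S(\beta x,t)}{\sigma}\ \Longrightarrow\ \sup_y\cS^+(y,x)+\sup_y\cS^-(y,x).
$$
For each $x$, the limit is $2^{-2/3}$ times a sum of two independent variables with law $F_{\mathrm{GOE}}$.
\end{theorem}

\begin{remark}
By Lemma \ref{Ent}, these statements hold for the von Neumann entropy and for every R\'enyi entropy. Part (b) gives the line tension $(\gamma^2+v^2)/(2\gamma)$ for a cut with velocity $|v|<\gamma$. Part (c) gives the entanglement velocity $2\gamma\rho(1-\rho)$. This equals the tension of a vertical cut only when $\rho=1/2$. At other densities the two cuts in Theorem \ref{Cut} leave $(x,t)$ in different directions.
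\end{remark}

\subsection{Proof of main theorems}

\subsubsection{Proof of Theorem \ref{Cut}}

By Proposition \ref{Markov}(b), Lemma \ref{Generic} applies to $W=\cF_x^+(t)$. By \eqref{ranks},
$$
h^+(y,0)+r^+(y,x;t)=\dim V-\left\{\dim(V\cap E_y^+)+\dim(W\cap E_y^+)-y\right\},
$$
while $h^+(x,t)=\dim V-\dim(V\cap W)$. So $\Delta^+$ is the variable $\Delta$ of that lemma. The sign $-$ follows by reflection. The last statement follows from \eqref{split} and Markov's inequality. \qed

\subsubsection{The domain wall}

This is the simplest case, because only one of the two flags contributes. Let $x=\lfloor\alpha\tau\rfloor$. By section \ref{sec:dyn}, we may work on an interval with $N=O(t^2)$ sites that contains $0$ and $x$.

Here $V=E_0^+$, so
$$
J^+(x,t)=r^+(0,x;t)-\max(-x,0).
$$
Since $\tfrac14(1-\alpha)^2-\max(-\alpha,0)=\tfrac14(1-|\alpha|)^2$, Proposition \ref{Markov}(c) and Theorem \ref{Known}(a) show that $J^+$ has the limit claimed for $S$.

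It remains to bound $J^-$. The number $h^-(x,t)$ is the rank of the block of $M(t)$ with rows $i\le x$ and columns $j\le0$. The shorter side of this block has length $h^-(x,0)$, so $J^-\le0$. For the other direction, note that
$$
h^-(y,0)-h^-(x,0)\ge-\max(x-y,0),\qquad r^-(y,x;t)\ge\max(x-y,0).
$$
The second inequality holds because the rows of $M(t)$ are linearly independent. Theorem \ref{Cut} now gives $J^-\ge-\Delta^-$. Thus $J^-=O(\log t)$ in probability, and \eqref{SJ} proves Theorem \ref{Main}(a).

\subsubsection{Correlation between the two flags}

\begin{lemma}\label{Corr}
On any finite chain and for any $t$, the flags $\cF^+(t)$ and $\cF^-(t)$ have maximal correlation at most
$$
\theta=\frac{\sqrt{Q^2-Q+1}}{Q}<1.
$$
The same bound holds for the arrays $R^+(\cdot,\cdot;t)$ and $R^-(\cdot,\cdot;t)$ on $\Z$.
\end{lemma}
\begin{proof}
Let $m_s^+$ and $m_s^-$ be the conditional expectations of $\varphi(\cF^+(t))$ and $\psi(\cF^-(t))$ given the circuit up to time $s$. By Proposition \ref{Markov}(a), $m_s^\pm$ is a function of $s$ and $\cF^\pm(s)$ only. These martingales have finite variation, and they jump only when a clock rings.

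Suppose that the clock at the bond $i$ rings at time $s$. By \eqref{lines}, the jumps have the form $a(\ell)$ and $b(\ell')$, where the functions $a=a_{i,s}$ and $b=b_{i,s}$ are determined by the earlier gates. Write $\mathrm{av}$ for the average over $(\ell,\ell')$. The formula for the covariation of two martingales gives
$$
\Cov\left(\varphi(\cF^+(t)),\psi(\cF^-(t))\right)=\E\int_0^t\sum_i\mathrm{av}(ab)\,ds.
$$
The two variances are given by the same formula with $a^2$ and $b^2$ in place of $ab$.

The first flag does not change if $\ell=\langle e_i\rangle$, and the second does not change if $\ell'=\langle e_{i+1}\rangle$. So $a(\langle e_i\rangle)=b(\langle e_{i+1}\rangle)=0$. The number of pairs with $\ell\ne\langle e_i\rangle$, $\ell'\ne\langle e_{i+1}\rangle$ and $\ell\ne\ell'$ is $Q^2-(Q-1)$. By the Cauchy--Schwarz inequality,
$$
|\mathrm{av}(ab)|\le\frac{\sqrt{Q^2-Q+1}}{Q(Q+1)}\Big(\sum_\ell a(\ell)^2\sum_{\ell'}b(\ell')^2\Big)^{1/2}=\theta\sqrt{\mathrm{av}(a^2)\,\mathrm{av}(b^2)}.
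$$
A second application of Cauchy--Schwarz, over $i$, $s$ and the expectation, proves the first statement.

On a finite chain $R^\pm$ is a function of $\cF^\pm(t)$. Letting the chain grow proves the inequality on $\Z$ for bounded functions of finitely many entries. Such functions are dense.
\end{proof}

\subsubsection{Operator entanglement and flat states}

Let each of $\alpha_+$ and $\alpha_-$ be either $\alpha$ or $-\alpha$, and put $\rho_\pm=(1-\alpha_\pm)/2$. Write $R^\pm_{s,s'}$ for the arrays formed from the gates in the time interval $(st,s't]$. Define
\begin{equation}\label{Lt}
\cL_t^\pm(y,s;x,s')=\frac{(s'-s)\rho_\pm^2\tau-\rho_\pm\beta(x-y)-R^\pm_{s,s'}\big(\alpha_\pm(s-1)\tau+\beta y,\ \alpha_\pm(s'-1)\tau+\beta x\big)}{\sigma}.
\end{equation}
We check the hypotheses of Proposition \ref{Indep}.

Condition (i) follows from Proposition \ref{Markov}(c), translation invariance, and Theorem \ref{Known}(a) at time $(s'-s)t$. Condition (ii) follows from \eqref{sub}, because the centering terms in \eqref{Lt} are additive. The error from interpolation is $O(1/\sigma)$. Condition (iii) holds because disjoint time intervals use disjoint sets of gates. Condition (iv) is Lemma \ref{Corr}. Therefore
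\begin{equation}\label{joint}
(\cL_t^+,\cL_t^-)(\cdot,0;\cdot,1)\ \Longrightarrow\ (\cS^+,\cS^-),
\end{equation}
with independent limits.

For part (b), take $\alpha_+=\alpha_-=\alpha$. By \eqref{split},
$$
\Sop(y,x;t)=R^+(y,x;t)+R^-(y,x;t)+x-y.
$$
Since $2\rho^2+\alpha=\tfrac12(1+\alpha^2)$ and $1-2\rho=\alpha$, the left side of (b) equals $\cL_t^+(y,0;x,1)+\cL_t^-(y,0;x,1)$. So (b) follows from \eqref{joint}.

For part (c), take $\alpha_\pm=\pm\alpha$, so that $\rho_+=\rho$ and $\rho_-=1-\rho$. For a flat state,
$$
h^+(y,0)-h^+(x,0)=\rho(x-y)+O(1),\qquad h^-(y,0)-h^-(x,0)=-\rho(x-y)+O(1).
$$
The inequality $\Delta^\pm\ge0$ in Theorem \ref{Cut} then gives, for all $x$ and $y$,
$$
J^\pm(x,t)\le R^\pm(y,x;t)+\rho_\pm(x-y)+O(1).
$$
Put $\zeta_t^\pm(x)=(\chi\tau-J^\pm(\beta x,t))/\sigma$. Since $\rho_\pm^2+\rho_\pm\alpha_\pm=\chi$, the last inequality becomes
\begin{equation}\label{oneside}
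\zeta_t^\pm(x)\ge\cL_t^\pm(y,0;x,1)-O(1/\sigma).
\end{equation}
By Proposition \ref{Markov}(d) and Theorem \ref{Known}(b), applied to translates of $A$ and of its complement, each $\zeta_t^\pm(x)$ converges in law to $\sup_y\cS(y,x)$.

Fix finitely many values of $x$, and take any subsequence along which the $\zeta_t^\pm(x)$ converge jointly with \eqref{joint}. By \eqref{oneside}, the limits satisfy $\zeta^\pm(x)\ge\sup_y\cS^\pm(y,x)$. The two sides have the same law, so they are equal almost surely. Part (c) now follows from \eqref{SJ}. \qed

\section{The brickwork circuit}\label{sec:brick}

In the brickwork circuit the positions of the gates are deterministic, so all of the fluctuations come from the gates themselves. The role of ASEP is played by a vertex model.

\subsection{The stochastic six-vertex model}

At each vertex of $\Z^2$, one path enters from the left and one from below. One of them leaves to the right and the other leaves upward. Suppose that the path of smaller species leaves to the right with probability $Q/(Q+1)$, whichever side it entered from. This is the colored stochastic six-vertex model with weights $b^{\rightarrow}=Q/(Q+1)$ and $b^{\uparrow}=1/(Q+1)$. Its asymmetry $b^\uparrow/b^\rightarrow$ and its spectral parameter $(1-b^\rightarrow)/(1-b^\uparrow)$ both equal $q$.

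Consider the columns $1,\ldots,n$. Let the species entering on the left decrease with the row, and let all paths entering from below have larger species than these. Let $\widetilde H_n(y,x)$ be the number of paths that enter on the left above row $y$ and leave column $n$ to the right in a row at most $x$. For $q<a<1/q$, put
$$
m(a)=\frac{(\sqrt a-\sqrt q)^2}{1-q},\qquad\sigma_a^3=\sqrt{\frac qa}\,\frac{(\sqrt a-\sqrt q)^2(1-\sqrt{qa})^2}{(1-q)^3},\qquad\beta_a=\frac{2\sigma_a^2}{m'(a)(1-m'(a))}.
$$
It is proved in \cite{ACH} that, as a function of $(y,x)$,
\begin{equation}\label{S6V}
\frac{m(a)n+m'(a)\beta_a(x-y)n^{2/3}-\widetilde H_n(\beta_ayn^{2/3},\,an+\beta_axn^{2/3})}{\sigma_an^{1/3}}\ \Longrightarrow\ \cS(y,x).
\end{equation}
The one-point case is due to Borodin, Corwin and Gorin \cite{BCG}.

\subsection{Definition of the circuit}

At each time $k=1,2,\ldots$, apply independent uniform gates from $\GL_2(\F)$ to all bonds $x$ with $x\equiv k\pmod 2$. For $|v|<\gamma$, put
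$$
\mathcal{E}(v)=\frac{Q+1-2\sqrt{Q(1-v^2)}}{Q-1},\qquad
c(v)^3=\frac{\sqrt Q\left((Q+1)\sqrt{1-v^2}-2\sqrt Q\right)^2}{2(Q-1)^3\sqrt{1-v^2}}.
$$

\begin{theorem}\label{Brick}
For every prime power $Q$ and every $|v|<\gamma$,
$$
\frac{t\,\mathcal{E}(v)-\Sop(0,\lfloor vt\rfloor;t)}{c(v)\,t^{1/3}}\ \Longrightarrow\ \xi^++\xi^-,
$$
where $\xi^+$ and $\xi^-$ are independent and have law $F_{\mathrm{GUE}}$.
\end{theorem}

\begin{remark}
The line tension $\mathcal{E}$ satisfies $\mathcal{E}(\gamma)=\gamma$ and $\mathcal{E}'(\gamma)=1$. These are the constraints proposed in \cite{JHN}. For qubits, $\mathcal{E}(0)=3-2\sqrt2$ bits per layer.
\end{remark}

\subsection{Proof of Theorem \ref{Brick}}

\subsubsection{Ranks between faces}

Place the gate on the bond $x$ at time $k$ at the vertex $((k+x)/2,(k-x)/2)$. The edges of $\Z^2$ are then the wires of the circuit, directed to the right and upward. A down-right path of faces is a time slice, and its faces are the bonds of that slice. The gates between two slices form a circuit.

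Let $P$ and $P'$ be faces with $P\le P'$ in both coordinates, and consider any such circuit that has $P$ on its first slice and $P'$ on its last. Gates that are not in the past of $P'$ can be commuted to the end. Gates that are not in the future of $P$ can be commuted to the beginning. Neither kind affects the ranks \eqref{ranks} between $P$ and $P'$. These ranks therefore depend only on the rectangle of gates with corners $P$ and $P'$, and we denote them by $r^\pm(P,P')$.

The displacement from $P$ to $P'$ along the chain is the number of columns of this rectangle minus the number of its rows. Define $R^\pm(P,P')$ from $r^\pm(P,P')$ as before. If $P'$ is to the right of $P$ but not above it, set $R^\pm(P,P')=0$. Cutting a rectangle along a vertical line shows that \eqref{sub} holds for any three faces $P\le P'\le P''$.

The proof of Proposition \ref{Markov} applies to any fixed sequence of gates. By Lemma \ref{Step}, each gate acts on the species as a vertex of the model above. So, when $P$ and $P'$ range over two vertical lines at distance $n$, each of the arrays $R^+$ and $R^-$ has the law of $\widetilde H_n$.

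These two arrays have maximal correlation at most $1/Q$. To see this, note that finitely many entries are functions of the two flags of one finite circuit. Reveal its gates one at a time, and argue as in Lemma \ref{Corr}. The martingale increments $a(\ell)$ and $b(\ell')$ now have mean zero. Hence
$$
|\mathrm{av}(ab)|=\frac{1}{Q(Q+1)}\Big|\sum_\ell a(\ell)b(\ell)\Big|\le\frac1Q\sqrt{\mathrm{av}(a^2)\,\mathrm{av}(b^2)}.
$$
Summing over the gates and using Cauchy--Schwarz gives the bound.

\subsubsection{The limit}

Let $n=(1+v)t/2$ and $a=(1-v)/(1+v)$. The condition $|v|<\gamma$ is equivalent to $q<a<1/q$. Let $P(s,x)$ be the face at $(sn,\,asn+\beta_axn^{2/3})$, with rounding in the first coordinate and interpolation in the second. Put
$$
\cL_t^\pm(y,s;x,s')=\frac{(s'-s)m(a)n+m'(a)\beta_a(x-y)n^{2/3}-R^\pm(P(s,y),P(s',x))}{\sigma_an^{1/3}}.
$$
Condition (i) of Proposition \ref{Indep} is \eqref{S6V}. For fixed arguments and large $t$ the faces are ordered, so \eqref{sub} gives (ii). Disjoint intervals use disjoint columns of gates, which gives (iii). Condition (iv) was just proved. Therefore $\cL_t^+(0,0;0,1)$ and $\cL_t^-(0,0;0,1)$ converge to independent variables with law $F_{\mathrm{GUE}}$.

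The rectangle between the bond $0$ at time $0$ and the bond $\lfloor vt\rfloor$ at time $t$ has $n+O(1)$ columns and $an+O(1)$ rows. By \eqref{split},
$$
\Sop(0,\lfloor vt\rfloor;t)=(2m(a)+1-a)n-\sigma_an^{1/3}\left(\cL_t^+(0,0;0,1)+\cL_t^-(0,0;0,1)\right)+O(1).
$$
Substituting the values of $n$, $a$ and $q$ gives $(2m(a)+1-a)n=t\,\mathcal{E}(v)$ and $\sigma_a^3n=c(v)^3t$, which proves the theorem. \qed

\end{document}
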